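\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\begin{trivlist}\item[]{\it Proof---}}
{\hfill$\square$\end{trivlist}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\Jac}{\operatorname{Jac}}
\title{On commuting superattracting germs of $\C^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $f_1,f_2$ be commuting holomorphic germs of $(\C^k,0)$ with nondegenerate leading terms of multiplicatively independent degrees. We show that they are critically finite. For $k\le4$ we classify these pairs: each is the product of a homogeneous pair and a pair of Chebyshev maps attached to a Kac--Moody Weyl group. The classification holds in every dimension for monomial leading terms and, more generally, for split ones. Already in $\C^2$ there are solutions which are not conjugate to weighted homogeneous maps.
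\end{abstract}

\section{Introduction}

Fatou \cite{Fatou}, Julia \cite{Julia} and Ritt \cite{Ritt} studied the equation
\begin{equation}\label{com}
f_1\circ f_2=f_2\circ f_1
\end{equation}
for rational functions of degrees $d_1,d_2\ge2$. Any map commutes with its iterates, and these solutions are excluded by the condition
\begin{equation}\label{ind}
d_1^{n_1}\ne d_2^{n_2}\quad\text{for all } n_1,n_2\ge1.
\end{equation}
The remaining ones are the power maps, the Chebyshev polynomials up to sign, and the Latt\`es maps. In several variables, Veselov \cite{Veselov} and Hoffman--Withers \cite{HW} attached commuting polynomial maps to every finite root system. Dinh and Sibony \cite{DS} proved that endomorphisms of $\P^k$ satisfying (\ref{com}) and (\ref{ind}) are quotients of affine maps. Further global results are due to Kaufmann \cite{Kaufmann} and, for skew products, to Nie and Zhao \cite{NZ}.

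This article deals with the local problem, where $f_1,f_2$ are germs at a superattracting fixed point. In one variable it is settled by B\"ottcher's theorem. In higher dimension a germ is in general not conjugate to its leading term \cite{HP}. Buff, Epstein and Koch \cite{BEK} characterized the germs which are, in terms of vector fields tangent to the postcritical set. To our knowledge the local equation had not been solved in any dimension $k\ge2$. The global theorems describe only the leading terms, and we will see that there are solutions of a different kind.

Give the coordinates $u_1,\dots,u_k$ positive integer weights $w_1,\dots,w_k$. A holomorphic germ $f$ of $(\C^k,0)$ is {\it regular of degree $d\ge2$} if its $j$-th component is $H_j$ plus terms of weight $>dw_j$, where $H_j$ is a weighted homogeneous polynomial of weight $dw_j$ and $H^{-1}(0)=\{0\}$. The map $H$ is the {\it leading term} of $f$. A change of coordinates is {\it tangent to the identity} if it adds to each $u_j$ terms of weight $>w_j$. A {\it monomial map} of degree $d$ of $\C^r$ has components $a_it_{\pi(i)}^d$, where $a_i\ne0$ and $\pi$ is a permutation preserving the weights.

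We now describe the models. A {\it Cartan system} on $\C^r$ is a family $c=(c_1,\dots,c_r)$ such that:
\begin{enumerate}
\item each $c_i$ is zero, or is a constant multiple of a monomial of weight $>2w_i$ in the variables $t_j$, $j\ne i$, with exponents in $\N$;
\item if $c_i\neq 0$ and $c_j\ne0$, then $t_j$ divides $c_i$ if and only if $t_i$ divides $c_j$.
\end{enumerate}
Let $I=\{i:\ c_i\ne0\}$. The substitutions $t_i\mapsto c_i/t_i$, $i\in I$, generate a group $W$, which is usually infinite. Let $Z_j(t)$ be the sum of the distinct terms of the orbit of $t_j$ under $W$. A monomial map $M$ is {\it compatible} with $c$ if $c_i\circ M=a_i^2c_{\pi(i)}^d$ for all $i$. In that case there is a unique regular germ $\psi^c_M$, with leading term $M$, such that
\begin{equation}\label{model}
\psi_M^c\circ Z=Z\circ M
\end{equation}
(Proposition \ref{exist}). Here is the main result.

\begin{theorem}\label{main}
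Let $f_1,f_2$ be regular germs of $(\C^r\times\C^l,0)$, with $r,l\geq 0$, satisfying {\rm(\ref{com})} and {\rm(\ref{ind})}. Suppose that their leading terms are split, that is, of the form $(M_j(z),L_j(y))$ where
\begin{enumerate}
\item $M_1,M_2$ are monomial maps;
\item the coordinates $y$ have equal weights, and no component of the critical set of $L_1$ is periodic under $L_1$.
\end{enumerate}
Then there is a unique Cartan system $c$, compatible with $M_1$ and $M_2$, such that a holomorphic change of coordinates tangent to the identity conjugates $f_j$ to
$$(z,y)\mapsto\big(\psi^c_{M_j}(z),L_j(y)\big),\qquad j=1,2.$$
Conversely, these two germs commute whenever $M_1,M_2$ commute and are compatible with $c$, and $L_1,L_2$ commute.
\end{theorem}

The homogeneous maps $L_1,L_2$ extend to endomorphisms of $\P^l$, so they are described by \cite{DS}. The first step of the proof needs no hypothesis on the form of the leading terms.

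\begin{theorem}\label{pcf}
Regular germs of $(\C^k,0)$ satisfying {\rm(\ref{com})} and {\rm(\ref{ind})} are critically finite: the forward images of their critical sets form finitely many germs of hypersurfaces.
\end{theorem}

In low dimension, the splitting can always be achieved by changing the weights.

\begin{corollary}\label{cor}
Let $k\le4$. Let $f_1,f_2$ be germs of $(\C^k,0)$ whose terms of lowest degree are nondegenerate homogeneous maps of degrees $d_1,d_2\geq 2$. If {\rm(\ref{com})} and {\rm(\ref{ind})} hold, then $(f_1,f_2)$ is conjugate to one of the pairs of Theorem \ref{main}.
\end{corollary}

\begin{remark}\rm
The restriction $k\le4$ is used only to know that the totally invariant hypersurfaces of endomorphisms of $\P^n$, $n<k$, are unions of hyperplanes. This is a classical conjecture for $n\geq 4$, which we do not prove. For $k\ge5$ and leading terms which are not split, our classification is therefore conditional on it.
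\end{remark}

In the following examples all the weights are $1$, and $\psi_d$ is the germ associated with $M(t)=(t_1^d,\dots,t_r^d)$. For a given $c$, the germs $\psi_d$ commute with each other.

\begin{example}\rm
For $c=(t_2^m,0)$, $m\ge3$, we have $Z=(t_1+t_2^m/t_1,\,t_2)$. The first component of $\psi_d$ is a Dickson polynomial, and $\psi_2(z)=(z_1^2-2z_2^m,\,z_2^2)$.
\end{example}

\begin{example}\rm
For $c=(t_2^2t_3,\,t_1^2t_3,\,0)$, the group $W$ is an affine Weyl group and $Z_1=\sum_{n\in\Z}t_1^{1-2n}t_2^{2n}t_3^{n(2n-1)}$ is a theta series.
\end{example}

\begin{example}\label{hyp}\rm
For $c=(t_2^m,t_1^n)$ with $m,n\ge3$, the group $W$ is a hyperbolic Weyl group of rank two, and
$$\psi_2(z)=(z_1^2-2z_2^m+\cdots,\ z_2^2-2z_1^n+\cdots).$$
None of the germs $\psi_d$, $d\geq 2$, is conjugate to a weighted homogeneous map (Proposition \ref{nothom}).
\end{example}

The models are the analogues for infinite Weyl groups of the maps of \cite{Veselov,HW}. The invariant theory behind them is due to Looijenga \cite{Looijenga}. Example \ref{hyp} should be compared with the endomorphisms of cusp singularities in \cite{Favre,GR}. The new assertion is that there are no other solutions.

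Let us outline the proof. The postcritical divisors carry a natural mass, which is the same for $f_1$ and $f_2$. Along an infinite orbit it would decay at the two rates $d_1$ and $d_2$, and this gives Theorem \ref{pcf}. Critical finiteness lets us split off the factor $L_j$. The other variables have formal B\"ottcher coordinates $t_i$, with poles along the hyperplanes $z_i=0$. Near such a hyperplane the germs become commuting polynomials in one variable, over a valued field on which they act nontrivially. These polynomials are powers or Dickson polynomials, and the second case produces the reflection $t_i\mapsto c_i/t_i$. The ring of formal functions is then the ring of invariants of these reflections.

\section{Critical orbits}

In this section we fix some notation and prove Theorem \ref{pcf}.

For a series $\phi$, let $v(\phi)$ be the least weight of its monomials and $\ini(\phi)$ its part of weight $v(\phi)$. Write $s\cdot u=(s^{w_j}u_j)_j$. If $f$ is regular of degree $d$ with leading term $H$, then $\ini(\phi\circ f)=\ini(\phi)\circ H$, so $v(\phi\circ f)=dv(\phi)$. The map
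$$f_s(u)=s^{-d}\cdot f(s\cdot u)$$
is holomorphic near $\{0\}\times\C^k$ and equals $H$ for $s=0$. (The subscript $s$ always has this meaning.) For a divisor $D$ with equation $\phi$, put $v(D)=v(\phi)$.

\begin{lemma}\label{push}
The germ $f$ is finite, of topological degree $d^k$, and $v(f_*D)=d^{k-1}v(D)$.
\end{lemma}

\begin{proof}
With $|u|=\max|u_j|^{1/w_j}$, the ratio $|f(u)|/|u|^d$ is bounded above and below near $0$. The preimages of $s^d\cdot\eta$ are thus the points $s\cdot\zeta$ with $\zeta$ bounded and $f_s(\zeta)=\eta$. For generic $\eta$, these $\zeta$ tend to the $d^k$ points of $H^{-1}(\eta)$ as $s\to0$. An equation of $f_*D$ is the product $N$ of the values of $\phi$ on the fibres of $f$, and
$$N(s^d\cdot\eta)=s^{d^kv(\phi)}\Big(\prod_{H(\zeta)=\eta}\ini(\phi)(\zeta)+o(1)\Big).$$
Hence $dv(N)=d^kv(\phi)$.
\end{proof}

\noindent{\it Proof of Theorem \ref{pcf}---}
Consider the Banach space of formal sums $\sum a_DD$ of irreducible germs of hypersurfaces, with the norm $\sum|a_D|v(D)$. By Lemma \ref{push}, the commuting operators $A_j=d_j^{-k}(f_j)_*$ have norm $1/d_j$, and $A_jf_j^*$ is the identity. Let $R_j$ be the divisor of $\Jac f_j$. The chain rule gives $R_2+f_2^*R_1=R_1+f_1^*R_2$. Applying $A_1A_2$, we get $(1-A_2)A_1R_1=(1-A_1)A_2R_2$. Therefore
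$$\Delta:=\sum_{n\ge1}A_1^nR_1=\sum_{n\ge1}A_2^nR_2.$$
The support $\mathcal P$ of $\Delta=\sum a_DD$ is the set of postcritical components of $f_1$, and also of $f_2$. Put $\mu(D)=a_Dv(D)>0$. Since $\Delta-A_j\Delta$ is a finite sum, all but finitely many $D\in\mathcal P$ satisfy
\begin{equation}\label{mass}
\mu(D)=\frac1{d_j}\sum_{D'\in\mathcal P,\ f_j(D')=D}\mu(D'),\qquad j=1,2.
\end{equation}

Suppose that $\mathcal P$ is infinite. It is a finite union of forward orbits of $f_1$. Up to a finite set, it is therefore a union of $p\ge1$ disjoint sequences $(D_{i,n})_{n\ge0}$ of distinct elements, with $f_1(D_{i,n})=D_{i,n+1}$. By (\ref{mass}), $\mu(D_{i,n})=\mu_id_1^{-n}$ for large $n$, with $\mu_i>0$.

The map $f_2:\mathcal P\to\mathcal P$ is finite-to-one and commutes with $f_1$. Hence $f_2(D_{i,n})=D_{\tau(i),n+b_i}$ for large $n$, for some map $\tau$ and integers $b_i$. By (\ref{mass}) the image of $f_2$ is cofinite in $\mathcal P$, so $\tau$ is a permutation. Then (\ref{mass}) gives $\mu_{\tau(i)}d_1^{-b_i}=\mu_i/d_2$. The product over $i$ yields $d_1^{\sum b_i}=d_2^p$, contrary to (\ref{ind}).
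\hfill$\square$

\medskip
From now on $h$ is a reduced equation of the postcritical set. If $f$ is an iterate of $f_1$ and $h'$ is a reduced equation of $\{h\circ f=0\}$, then
\begin{equation}\label{div}
h\mid h',\qquad h\circ f=\text{unit}\cdot h'\cdot\Jac f.
\end{equation}
Indeed, $\{h=0\}$ is forward invariant and contains the critical values. The equality is checked at generic points of divisors, where $f$ has the form $(x,q)\mapsto(x,q^e)$.

\section{Invariant series and convergence}

We construct here the germs $\psi^c_M$. We also show that formal conjugacies converge, so that the following sections can work with formal series.

Let $c$ be a Cartan system. For $i\in I$, write $X_i=c_i/t_i^2=\kappa_it^{\alpha_i}$. The monomial $X_i$ has positive weight, and the substitution $s_i:t_i\mapsto c_i/t_i$ sends $t^\gamma$ to $t^\gamma X_i^{\gamma_i}$. We also denote by $s_i$ the reflection $\gamma\mapsto\gamma+\gamma_i\alpha_i$ of $\Z^r$. We consider series $\sum a_\gamma t^\gamma$, $\gamma\in\Z^r$, having finitely many terms of weight less than any given bound. Such a series is {\it invariant under $s_i$} if $a_{s_i\gamma}=\kappa_i^{\gamma_i}a_\gamma$ for all $\gamma$. Let $S_c$ be the ring of series which are invariant under all the $s_i$, $i\in I$, and have no negative power of $t_j$ for $j\notin I$.

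\begin{proposition}\label{exist}
We have $\ini(Z_j)=t_j$ and $S_c=\C[[Z_1,\dots,Z_r]]$. If $M$ is compatible with $c$, then {\rm(\ref{model})} defines a convergent regular germ $\psi_M^c$ with leading term $M$.
\end{proposition}

\begin{proof}
The matrix $(-(\alpha_i)_j)_{i,j\in I}$ is a generalized Cartan matrix. We use the following property of its Weyl group \cite[Proposition 3.12]{Kac}: if $\lambda$ is dominant, then $\lambda-w\lambda$ is a nonnegative combination of simple roots for every $w$.

Let $\lambda\in\N^r$. A word in the $s_i$ sends $t^\lambda$ to $t^\lambda\prod X_i^{n_i}$. The integers $n_i$ obey the same recursion as the coefficients of $\lambda-w\lambda$ for a dominant weight with labels $(\lambda_i)_{i\in I}$. Thus $n_i\ge0$. It follows that the orbit of $t^\lambda$ has finitely many terms of bounded weight, and that $t^\lambda$ is its only term of least weight. In particular, distinct terms of the orbit have distinct exponents. The sum of the orbit is then an element of $S_c$ with initial form $t^\lambda$.

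Conversely, an exponent $\gamma$ of least weight in an element of $S_c$ has $\gamma_i\ge0$ for $i\in I$, since otherwise $s_i\gamma$ would have smaller weight. Initial forms of elements of $S_c$ are thus polynomials, and successive approximation gives $S_c=\C[[Z]]$.

Compatibility means that $s_{\pi(i)}(\phi\circ M)=(s_i\phi)\circ M$ for every monomial $\phi$. Hence $Z_j\circ M\in S_c$. This defines a formal map $\psi=\psi_M^c$ with leading term $M$.

Since $n_i\ge0$, the map $Z_s(\zeta)=s^{-1}\cdot Z(s\cdot\zeta)$ is holomorphic for $s$ small and $\zeta$ near the unit torus, and it is the identity for $s=0$. So $\psi_s=Z_{s^d}\circ M\circ Z_s^{-1}$ is holomorphic there too. Its Taylor coefficients in $s$ are the weighted homogeneous parts of $\psi$. By the Cauchy inequalities they grow at most geometrically on the unit torus, hence on the unit polydisc. Thus $\psi$ converges.
\end{proof}

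\begin{lemma}\label{conv}
Let $f,g$ be regular germs with the same leading term $H$. A formal map $\Psi$ tangent to the identity such that $\Psi\circ f=g\circ\Psi$ is convergent.
\end{lemma}

\begin{proof}
Choose a torus $\{|\zeta_j|=\rho_j\}$ on which one monomial of $\Jac H$ dominates the others, so that $DH$ is invertible there. Let $\|\cdot\|$ be the supremum norm on this torus. Write $\Psi(s\cdot\zeta)=s\cdot(\zeta+\eta)$, with $\eta=\sum_{m\ge1}s^m\eta_m(\zeta)$. The $j$-th component of $\eta_m$ is a polynomial of weight $m+w_j$. The equation becomes
$$DH(\zeta)\,\eta=\sum_{m\ge1}s^{dm}\eta_m(f_s(\zeta))-N(s,\zeta,\eta),$$
where $N=g_s(\zeta+\eta)-f_s(\zeta)-DH(\zeta)\eta$ is holomorphic and $N=O(|s|+|\eta|^2)$.

By homogeneity and the maximum principle, $\|\eta_m\circ f_s\|\le C^m\|\eta_m\|$ for $s$ in a fixed disc. The coefficient of $s^{n+1}$ on the right involves only $\eta_1,\dots,\eta_n$. Put $Y_n=\sum_{m\le n}\|\eta_m\|\epsilon^m$. As long as $\epsilon$ and $Y_n$ are small, the Cauchy inequalities give
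$$Y_{n+1}\le C'\big(C\epsilon^{d-1}Y_n+\epsilon+Y_n^2\big),$$
with $C'$ independent of $n$ and $\epsilon$. For small $\epsilon$ we get $Y_n\le3C'\epsilon$ by induction. Hence $\Psi$ converges.
\end{proof}

\section{B\"ottcher coordinates}

In this section and the next, $f_1,f_2$ satisfy the hypotheses of Theorem \ref{main}. We write $f,d,M,L$ for $f_1,d_1,M_1,L_1$, and $H=(M,L)$. We first normalize the coordinates $y$, then the coordinates $z$.

\begin{proposition}\label{split}
After a formal change of coordinates tangent to the identity, $y\circ f_j=L_j(y)$ for $j=1,2$.
\end{proposition}

The proof compares the postcritical set with its initial form. Put
$$F(s,u)=(s^d,f_s(u)),\qquad \hat h(s,u)=s^{-v(h)}h(s\cdot u),$$
and define $\hat h'$ in the same way. The functions $\hat h,\hat h'$ are reduced. We identify $\C^k$ with $\{s=0\}$. Call a hypersurface of $\C^k$ {\it vertical} if it is the product of $\C^r$ and an irreducible cone in $\C^l$. Images of vertical hypersurfaces under $H$ are vertical.

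For vertical $D$, let $n(D)$ and $n'(D)$ be the orders of $\ini(h)$ and $\ini(h')$ along $D$, and let $e(D)$ be the ramification index of $H$ along $D$. Taking initial forms in (\ref{div}), we find
\begin{equation}\label{nn}
n(D)\le n'(D),\qquad n'(D)-1=e(D)\big(n(H(D))-1\big).
\end{equation}

\begin{lemma}\label{simple}
For every vertical $D$, we have $n(D)\le1$.
\end{lemma}

\begin{proof}
By (\ref{nn}), the finite set of vertical $D$ with $n(D)\ge2$ is forward invariant. If it is not empty, it contains a cycle. By hypothesis $e(D)=1$ on this cycle. Then (\ref{nn}) gives $n(D)=n'(D)=n(H(D))$. Near a generic point of a member $D$ of the cycle, the functions $\hat h$, $\hat h'$ and $\hat h\circ F$ therefore differ by units.

Let $\mathcal J$ be the ideal generated by $\hat h$ and its derivatives along the vector fields tangent to $\{s=0\}$. It vanishes on $D$ because $n(D)\ge2$. Outside $\{s=0\}$ its zeros are the singular points of $\{\hat h=0\}$. Their closure meets $\{s=0\}$ in dimension at most $k-2$. So $D$ is a component of the zero set of $\mathcal J$, with some multiplicity $\ell(D)>0$.

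Near a generic point of $D$, the map $F$ has the form $(s,x)\mapsto(s^d,x)$ in suitable coordinates. Hence $F^*\mathcal J=\mathcal J$ there, and $\ell(D)=d\,\ell(H(D))$. This is impossible along a cycle.
\end{proof}

\noindent{\it Proof of Proposition \ref{split}---}
Suppose that the $y$-component of $f_s$ is $L(y)+s^ma(z,y)+O(s^{m+1})$, with $m\ge1$. We claim that the rational vector field $\xi=DL(y)^{-1}a$ is polynomial.

Let $\mathcal D$ be the finite set of vertical $D$ with $n(H(D))=1$. By (\ref{nn}) and Lemma \ref{simple}, it is forward invariant, it contains the critical vertical hypersurfaces, and $n'=1$ on it. Let $q_D(y)$ be an irreducible equation of $D\in\mathcal D$. In local coordinates $(s,x,q_D)$ at a generic point of $D$, the hypersurface $\{\hat h'=0\}$ is a graph $q_D=b_D(s,x)$, with $b_D=O(s)$. When $n(D)=1$ this graph is also $\{\hat h=0\}$. Writing $D'=H(D)$ and $e=e(D)$, we obtain
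\begin{equation}\label{graph}
(q_{D'}-b_{D'})\circ F=\text{unit}\cdot(q_D-b_D)^e.
\end{equation}

Let $j\geq 1$ be the least order in $s$ of the $b_D$, $D\in\mathcal D$. Modulo $s^{\min(m,dj)}$, the left side of (\ref{graph}) equals $q_{D'}\circ L$, which is a unit times $q_D^e$. Comparing the coefficients of $q_D^{e-1}$ shows that every $b_D$ vanishes to order at least $\min(m,dj)$. Hence $j\ge m$.

The coefficient of $s^m$ on the left of (\ref{graph}) is now $\xi(q_{D'}\circ L)$. On the right, it is divisible by $q_D^{e-1}$. Choose local coordinates in which $L$ is $(x,q)\mapsto(x,q^e)$ and $q^e=q_{D'}\circ L$. Then $\xi(q)$ is holomorphic by this divisibility, and $\xi(x)$ is holomorphic because $DL\cdot\xi=a$. So $\xi$ has no pole along $D$. Since its poles can lie only on critical vertical hypersurfaces, the claim follows.

The new coordinates $(z,y+\xi)$ replace $m$ by $m+1$. Iterating, we get formal coordinates in which $y\circ f=L(y)$.

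Suppose that $y\circ f_2-L_2(y)$ is not zero, and let $b$ be its part of least weight. We have $L(y\circ f_2)=(y\circ f_2)\circ f$. If $b$ raises the weight of $L_2$ by $m$, the first correction to $L\circ L_2$ raises the weight by $dm$ on the right. On the left it is $DL(L_2(y))\,b$ and raises the weight by $m$. This forces $DL(L_2(y))\,b=0$, a contradiction.
\hfill$\square$

\medskip
We keep these formal coordinates. The relations (\ref{div}) remain true in $\C[[z,y]]$. Let $\R$ be the completion of $\C[z_1^{\pm1},\dots,z_r^{\pm1},y]$ for the valuation $v$, and let $\R^+=\{v>0\}$. Let $\R_i\subset\R$ be the subring of series with no negative power of $z_i$. Then
\begin{equation}\label{inter}
\C[[z,y]]=\bigcap_{i=1}^r\R_i .
\end{equation}
The pull-back $f_j^*$ acts on $\R$ and multiplies $v$ by $d_j$.

\begin{lemma}\label{bott}
There is a unique $t=(t_1,\dots,t_r)$, with $t_i\in z_i(1+\R^+)$, such that $f^*t=M(t)$. It also satisfies $f_2^*t=M_2(t)$. If $M(z)=(z_1^d,\dots,z_r^d)$, then $t_j$ is a unit of $\R_i$ for $j\ne i$.
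\end{lemma}

\begin{proof}
Write $f^*z_j=a_jz_{\pi(j)}^dU_j$, with $U_j\in1+\R^+$, and $t_j=z_j\exp\eta_j$. The equation is $d\eta_{\pi(j)}=\log U_j+f^*\eta_j$. It has a unique solution in $\R^+$, since $f^*$ is a contraction there. If $M$ is the pure power map and $j\ne i$, then $U_j\in\R_i$ and $f^*\R_i\subset\R_i$. So $\eta_j\in\R_i$.

Define $t'$, with $t'_i\in z_i(1+\R^+)$, by $M_2(t')=f_2^*t$. Commutation gives $M_2(f^*t')=M_2(M(t'))$. Roots are unique in $1+\R^+$, so $f^*t'=M(t')$ and $t'=t$.
\end{proof}

Every element of $\R$ is a series in $t^{\pm1}$ and $y$, and $v$ is still computed from the weights.

\section{Reflections and the group $W$}

We now determine the rings $\R_i$ in the coordinates $(t,y)$. Theorem \ref{main} will follow from (\ref{inter}).

\begin{proposition}\label{wall}
For each $i$, one of the following holds.
\begin{enumerate}
\item $\R_i$ is the ring of series with no negative power of $t_i$. We then put $c_i=0$.
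\item $\R_i$ is the ring of series invariant under $t_i\mapsto c_i/t_i$, where $c_i$ is a constant multiple of a Laurent monomial of weight $>2w_i$ in the $t_j$, $j\ne i$.
\end{enumerate}
\end{proposition}

Replacing $f_1,f_2$ by iterates does not change $t$. The map $M_2$ preserves the finite set of fixed points of $M_1$ in $(\C^*)^r$, so $M_1,M_2$ have a common periodic point there. After iterating and rescaling the $z_j$, we may therefore assume, for the proof of this proposition, that $M_1$ and $M_2$ are pure power maps.

Fix $i$ and write $T=t_i$. Let $\K$ be the completion of $\C[(t_j^{\pm1})_{j\ne i},y]$. By Lemma \ref{bott}, $\K\subset\R_i$. The map $f_j^*$ acts on $\K$ by composition with the map $H'_j$ induced by $(M_j,L_j)$ on $\Omega=(\C^*)^{r-1}\times\C^l$. We denote by $\sigma$ the action of $f^*$ on $\K$. An exponent $\sigma$ means that it is applied to coefficients.

Let $\R_i^-$ be the space of series involving only negative powers of $T$. Successive approximation on initial forms gives $\R=\R_i\oplus\R_i^-$. So $\R_i$ contains a unique element
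$$x=x(T)=T+\sum_{n\ge1}b_nT^{-n},\qquad b_n\in\K,$$
and $v(b_n)>(n+1)w_i$. Since $\ini(x)=z_i$, the elements of $\R_i$ are the $v$-adically convergent power series in $x$ over $\K$.

For each $n$, there is a unique monic polynomial $P_n\in\K[X]$ with $P_n(x)\in T^n+\R_i^-$. It is the Faber polynomial of $x$. If $b_m$ is given degree $m+1$, the coefficient of $X^{n-j}$ in $P_n$ is a polynomial of degree $j$, homogeneous in $b_1,\dots,b_{j-1}$. The element $f^*x$ lies in both $\R_i$ and $T^d+\R_i^-$. Hence, with $P=P_d$,
\begin{equation}\label{twist}
x^\sigma(T^d)=P(x(T)).
\end{equation}
The analogous equation holds for every composition of $f_1$ and $f_2$.

The coefficient of $T^{d-1-n}$ in (\ref{twist}) expresses $db_n$ in terms of $P$, the preceding $b_m$ and their images under $\sigma$. Consequently, over any field to which $\sigma$ extends, (\ref{twist}) has at most one solution of the form $T+O(1)$.

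The next two lemmas solve this system. A general theorem on commuting twisted rational maps, for commuting automorphisms of an algebraically closed field, is proved in \cite{NZ}. We give a direct argument adapted to our coefficient ring.

\begin{lemma}\label{lead}
Suppose that $x\ne T$. Then $b_1\ne0$ and $v(b_n)>(n+1)v(b_1)/2$ for $n\ge2$. Moreover $\ini(b_1)\circ H_1'=\ini(b_1)^d$.
\end{lemma}

\begin{proof}
Let $\rho=\min_{n<d}v(b_n)/(n+1)$. It is finite, since otherwise $P=X^d$ and $x=T$. The recursion given by (\ref{twist}) shows that $v(b_n)\ge(n+1)\rho$ for all $n$. Let $\bar b_n$ be the part of $b_n$ of weight $(n+1)\rho$. These are regular functions on $\Omega$, not all zero. For $p\in\Omega$, put $\bar x_p(T)=T+\sum\bar b_n(p)T^{-n}$.

Take the corresponding homogeneous parts in (\ref{twist}) and its analogues. For every composition $\phi$ of $H_1'$ and $H_2'$, of degree $N$, we obtain a monic polynomial $P_{\phi,p}\in\C[X]$ of degree $N$ such that
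\begin{equation}\label{fibre}
\bar x_{\phi(p)}(T^N)=P_{\phi,p}(\bar x_p(T)).
\end{equation}

Let $p$ be fixed by an iterate $\phi$ of $H_1'$. Then $\bar x_p$ is the inverse B\"ottcher series of $P_{\phi,p}$. The fixed points of $\phi$ form a finite set preserved by $H_2'$. So some point $p'=(H_2')^m(p)$ is periodic for both maps. By (\ref{fibre}), the return polynomials at $p'$ commute, and their degrees satisfy (\ref{ind}). By the theorem of Fatou, Julia and Ritt, they are conjugate to powers or to Chebyshev polynomials up to sign. Thus $\bar x_{p'}$ is rational, and (\ref{fibre}) shows that $\bar x_p$ is algebraic.

A polynomial with an algebraic B\"ottcher function is conjugate to a power or to a Chebyshev polynomial up to sign \cite{BB}. Hence $\bar b_n(p)=0$ for $n\ge2$.

The periodic points of an endomorphism of projective space are Zariski dense \cite{BD}, so those of $H_1'$ are Zariski dense in $\Omega$. Therefore $\bar b_n=0$ for $n\ge2$, and $\bar b_1\ne0$. Finally, the right side of (\ref{fibre}) is invariant under $T\mapsto\bar b_1(p)/T$. This gives $\bar b_1\circ H'_1=\bar b_1^d$.
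\end{proof}

\begin{lemma}\label{exact}
If $x\ne T$, then $x=T+b_1/T$ and $\sigma(b_1)=b_1^d$.
\end{lemma}

\begin{proof}
Let $\LL$ be an algebraic closure of the completed field of fractions of $\K$. Extend $\sigma$ to an embedding of $\LL$ in itself. The extension of $v$ to $\LL$ is unique, so $v\circ\sigma=dv$.

Regard $h\in\R_i$ as a power series in $x$. By the Weierstrass preparation theorem, it has a finite set $V$ of zeros in the disc $\{v\ge w_i\}$ of $\LL$, and the zeros of $h^\sigma$ in $\{v\ge dw_i\}$ form the set $\sigma(V)$. The chain rule in the coordinates $((t_j)_{j\ne i},x,y)$ shows that $P'(x)$ divides $\Jac f$ in $\R_i$. By (\ref{div}), both $h$ and $P'(x)$ divide $f^*h=h^\sigma(P(x))$.

Let $C$ be the set of critical points of $P$. It lies in $\{v\ge w_i\}$, since the coefficient of $X^{d-j}$ in $P$ has valuation greater than $jw_i$. Thus
$$\Theta=\sigma^{-1}\circ P:\ V\cup C\longrightarrow V$$
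is well defined. The set $V_0=\bigcup_{n\ge1}\Theta^n(C)$ is finite.

Choose a square root $\beta$ of $b_1$ and use the coordinate $Y=X/\beta$. Congruences are taken modulo $\{v>0\}$. By Lemma \ref{lead},
$$P(\beta Y)/\sigma(\beta)\equiv\pm T_d(Y),\qquad\text{where }T_d(U+U^{-1})=U^d+U^{-d}.$$
The polynomial $T_d$ has $d-1$ simple critical points, different from $\pm2$. So $C$ consists of $d-1$ distinct points, congruent to these. The set $V_0$ lies in the two residue classes of $\pm2$, and it meets both.

Since $T_d'(\pm2)\ne0$, the map $\Theta$ divides $v(Y-Y')$ by $d$ whenever $Y,Y'\in V_0$ are in the same class. As $V_0$ is finite, it has exactly one point in each class.

Return to the coordinate $X$, and let $q(X)=(X-m)^2-4b$ be the monic polynomial with zero set $V_0$. The polynomial $q^\sigma(P)$ has degree $2d$. It vanishes on $V_0$, and doubly on $C$. Hence
$$d^2q^\sigma(P)=q\,P'^2.$$
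Substitute $X=m+T+b/T$, and write $P(X)=\sigma(m)+U+\sigma(b)/U$, with $U=T^d(1+O(1/T))$. The last equation becomes $T\,dU/dT=d\,U$, so $U=T^d$. Thus $m+T+b/T$ is a solution of (\ref{twist}), and it equals $x$ by uniqueness. Invariance of $P(x)$ under $T\mapsto b/T$ gives $\sigma(b)=b^d$.
\end{proof}

\noindent{\it Proof of Proposition \ref{wall}---}
If $x=T$, we are in the first case. Otherwise let $E$ be the divisor of $\ini(b_1)$ in $\Omega$. We have $(H_1')^*E=dE$. So $H_1'$ permutes the components of $E$, and each of their cycles is ramified. But $H_1'$ has no periodic critical hypersurface in $\Omega$. Hence $E=0$, and $c_i:=\ini(b_1)$ is a constant multiple of a Laurent monomial in the $t_j$.

Write $b_1=c_i(1+\eta)$, with $v(\eta)>0$. Then $1+\sigma(\eta)=(1+\eta)^d$, which gives $dv(\eta)=v(\eta)$ and $\eta=0$. So $x=t_i+c_i/t_i$, and every element of $\R_i$ is invariant under $t_i\mapsto c_i/t_i$. The converse follows from $\R=\R_i\oplus\R_i^-$, because $\R_i^-$ contains no nonzero invariant series.
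\hfill$\square$

\begin{lemma}\label{cartan}
The family $c=(c_1,\dots,c_r)$ is a Cartan system.
\end{lemma}

\begin{proof}
Define $I$, $\alpha_i$ and the reflections $s_i$ of $\Z^r$ as in Section 3. For $i\in I$, the series $z_i$ contains the term $t_i$, hence also $c_i/t_i$. By (\ref{inter}), $(\alpha_i)_j\ge0$ for $j\notin I$.

Let $g$ be a product of the $s_i$ and let $\lambda\in\N^r$. The series $z^\lambda$ has initial form $t^\lambda$, and by invariance it contains $t^{g\lambda}$. So either $g\lambda=\lambda$, or $t^{g\lambda}$ has greater weight than $t^\lambda$. By symmetry, $g\lambda\in\N^r$ implies $g\lambda=\lambda$.

We deduce that if all the coordinates of $\lambda$ are positive, then $(g\lambda)_j\ne0$ for $j\in I$. Otherwise $g^{-1}s_jg$ would fix $\lambda$. For every $\gamma\in\Z^r$ and large $n$, it would send $n\lambda+\gamma$ into $\N^r$, and therefore fix $\gamma$. This is absurd for a reflection.

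Let $i\ne j$ be in $I$, and put $p=(\alpha_i)_j$, $q=(\alpha_j)_i$. If $p<0$, choose $\lambda_i=1$ and $\lambda_j=-p$; then $(s_i\lambda)_j=0$. If $p=0<q$, choose $\lambda_i=q$ and $\lambda_j=1$; then $(s_js_i\lambda)_i=0$. Both cases are excluded by the preceding paragraph.
\end{proof}

\noindent{\it End of the proof of Theorem \ref{main}---}
We return to the original germs, before iteration. We have $f^*\R_i\subset\R_{\pi(i)}$. Applying this to $t_i+c_i/t_i$ gives
$$a_it_{\pi(i)}^d+\frac{c_i\circ M}{a_it_{\pi(i)}^d}\in\R_{\pi(i)}.$$
By Proposition \ref{wall}, $c_i\circ M=a_i^2c_{\pi(i)}^d$. So $M_1$ is compatible with $c$, and likewise $M_2$.

By (\ref{inter}) and Propositions \ref{exist} and \ref{wall}, the series $Z_j(t)$ belong to $\C[[z,y]]$, and $\ini(Z_j)=z_j$. Thus $(Z,y)$ are formal coordinates tangent to the identity. In these coordinates $f_j$ is $(\psi^c_{M_j},L_j)$, by Lemma \ref{bott} and (\ref{model}). The change of coordinates converges by Lemma \ref{conv}.

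For uniqueness, note that changes of coordinates tangent to the identity preserve $\R$ and the $\R_i$. The functions $y$ of Proposition \ref{split} are unique, by the comparison of weights at the end of its proof, and so is $t$. Hence $f$ determines the element $x\in\R_i\cap(t_i+\R_i^-)$. For the model built from $c$, every element of $\R_i$ is invariant under $s_i$ if $c_i\neq 0$, and has no negative power of $t_i$ if $c_i=0$. So this element is $t_i+c_i/t_i$, and $f$ determines $c$.

The converse follows from the identity $\psi^c_{M_1}\circ\psi^c_{M_2}=\psi^c_{M_1\circ M_2}$.
\hfill$\square$

\section{Commuting germs in dimension at most four}

This section contains the proof of Corollary \ref{cor} and the list of solutions in $\C^2$. We use two known results.

\begin{enumerate}
\item[(a)] Let $g_1,g_2$ be endomorphisms of $\P^n$ satisfying (\ref{com}) and (\ref{ind}). There is a function $\nu$ on irreducible hypersurfaces, with values in $\{1,2,\dots,\infty\}$ and equal to $1$ with finitely many exceptions, such that $\nu(g_j(D))=e_j(D)\nu(D)$. Here $e_j(D)$ is the ramification index of $g_j$ along $D$ \cite[Corollaire 1.3]{DS}.
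\item[(b)] For $n\le3$, a totally invariant hypersurface of an endomorphism of $\P^n$ of degree at least $2$ is a union of hyperplanes. See \cite{FS,CLN} for $n=2$ and \cite{Horing} for $n=3$.
\end{enumerate}

\noindent{\it Proof of Corollary \ref{cor}---}
Let $H_1,H_2$ be the homogeneous leading terms. Suppose that $H_1$ has a periodic critical hypersurface. If $k\ge2$, apply (a) to the induced maps of $\P^{k-1}$. This hypersurface has $\nu=\infty$. The union $\Sigma$ of the hypersurfaces with $\nu=\infty$ is totally invariant under both maps, and by (b) it consists of hyperplanes. If $k=1$, take $\Sigma=\{0\}$.

The linear forms $\ell_i$ defining these hyperplanes are independent. Indeed, for suitable arbitrarily large $N$, the form $\ell_i\circ H_1^N$ is proportional to $\ell_i^{d_1^N}$, and high powers of pairwise nonproportional forms are independent.

Take the $\ell_i$ as a first block $z^{(1)}$ of coordinates. The corresponding components of $H_1$ and $H_2$ are monomial maps of $z^{(1)}$. Restrict $H_1,H_2$ to the invariant subspace $\{z^{(1)}=0\}$ and repeat. We end with blocks $z^{(1)},\dots,z^{(p)},y$ such that the restriction $L_1$ of $H_1$ to $\{z=0\}$ has no periodic critical hypersurface. Either $p=0$ or an empty block $y$ is allowed.

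Fix an integer $B>\max(d_1,d_2)$. Give $y$ the weight $N$, and give $z^{(i)}$ the weight $N+B^{p-i}$, where $N>B^p$. A monomial of degree $d_j$ containing a variable from a block preceding $z^{(i)}$ has weight greater than $d_j(N+B^{p-i})$. So does every monomial of degree greater than $d_j$. In the same way, among monomials of degree at least $d_j$, only those of degree $d_j$ in $y$ alone have weight at most $d_jN$. For these weights, $f_1$ and $f_2$ are therefore regular with split leading terms, and Theorem \ref{main} applies.
\hfill$\square$

\medskip
For $k=2$, either $l=2$ or $r=2$. If $l=2$, the pair is conjugate to its leading terms. These induce commuting maps of $\P^1$ without periodic critical points, which are Latt\`es maps by Ritt's theorem. If $r=2$, then after rescaling and permuting the variables, $c$ is one of
$$(0,0),\qquad(t_2^m,0),\qquad(t_2^m,t_1^n)\ \text{ with }mn>4.$$
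The first two cases give monomial maps and Dickson maps. The next proposition shows that the third case does not reduce to weighted homogeneous maps.

\begin{proposition}\label{nothom}
Let $M(t)=(t_1^d,\dots,t_r^d)$ be compatible with $c$. If the vectors $\alpha_i$, $i\in I$, span $\C^r$, then $\psi=\psi_M^c$ is not conjugate to a weighted homogeneous map, for any choice of positive weights.
\end{proposition}

\begin{proof}
Such a map would have degree $d$, by Lemma \ref{push}. Its Euler field would give a vector field $\xi\ne0$ satisfying $\xi(\psi^*\phi)=d\,\psi^*(\xi\phi)$ for all $\phi$. This field extends to a continuous derivation of $\R$ which preserves each $\R_i$.

The series $\eta_j=\xi(t_j)/t_j$ is invariant under $t\mapsto M(t)$, so it is constant. Hence $\xi=\sum\eta_jt_j\,\partial/\partial t_j$. For $i\in I$, the series $\xi(t_i+c_i/t_i)$ must be invariant under $s_i$. This means that $\sum_j\eta_j(\alpha_i)_j=0$. Thus $\xi=0$, a contradiction.
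\end{proof}

\end{document}
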